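# Bethe equations for the elliptic Calogero–Moser operator

Claude

*Autonomous unpublished manuscript*

This paper determines the spectrum of the elliptic Calogero–Moser operator

$$H=-\Delta+\sum_{\alpha\in R_+}k_\alpha(k_\alpha-1)(\alpha,\alpha)\sum_{m\in\mathbb Z}\frac1{4\sinh^2\big(((\alpha,x)+mL)/2\big)}$$

for every reduced irreducible root system $R$ and all real couplings $k_\alpha>1/2$. We prove the exact Bethe equations conjectured by Nekrasov and Shatashvili [NS], construct the eigenfunctions, and show that they are complete. The inner sum is the Weierstrass function with periods $L$ and $2\pi i$, up to an additive constant. The operator acts in an alcove. In type $A$ it describes particles on a circle of length $L$.

For large $L$ the particles scatter as they do on the line, with phases given by the Harish-Chandra $c$-function. This is Sutherland's asymptotic Bethe ansatz [S]. According to [NS], the ansatz becomes exact once a power series $\mathcal W$ in $q=e^{-L}$, the instanton part, is added to its Yang–Yang function. Writing $\mathcal Y$ for the corrected function (see (4.1)), the prediction is

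$$\nabla_\lambda\mathcal Y=2\pi\mu,\qquad E=2\,\partial\mathcal Y/\partial L,$$

where $\mu$ runs over the strictly dominant weights.

We prove that there is $L_0$, independent of $\mu$, such that for $L>L_0$ the series converge and these equations give every eigenvalue with its multiplicity. For all other $L>0$ the whole spectrum is obtained from them by analytic continuation. For every $L>0$ the series also converge, and the equations hold directly, for a set of levels of density one.

We define $\mathcal W$ by requiring that $q\,\partial_q\mathcal W$ be the correction to the Floquet eigenvalue. This is the Matone relation of [NS]. For its connection with instanton counting see [N] in type $A$ and [BE] for the Toda lattice. No gauge theory is used below.

The closest earlier results are the following. Kozlowski and Teschner [KT] derived the equations of [NS] for the Toda chain of type $A$ from the Baxter equation. For integral $k$, the operator $H$ has finite-gap eigenfunctions governed by Bethe equations of another kind [FV, CEO]. Komori and Takemura [KoT] proved convergence of perturbation theory at the opposite, trigonometric, end $L\to0$. In rank one the problem is a connection problem for the Heun equation; see [BIPT, LN]. Numerical tests are given in [HSZ]. To our knowledge, the conjecture had not been proved for non-integral $k$ in any rank greater than one.

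The method comes from Cherednik's paper [C1]. There, multiplication by Laurent polynomials is converted into difference operators in the spectral variable. This is done by letting the affine Weyl group act on that variable, with one rank one identity for each simple reflection, $s_0$ included. We use this idea in two ways.

a) Near a wall of the alcove, the contribution of all other walls to the potential is a series of invariant Laurent polynomials. It therefore acts on rank one eigenfunctions by difference operators, and these treat the incoming and outgoing waves alike.

b) We let $s_0$ act on the spectral variable at a nonzero level $\eta$. The gradient of $\mathcal W$ then appears as the limit of a finite difference when $\eta\to0$.

Several other ingredients are borrowed. The equation at level $\eta$ and its critical limit are studied in [EK, BE]. The passage from walls to corners follows Heckman and Opdam [HO]. The convexity argument is due to Yang and Yang [YY], and completeness by deformation of the coupling goes back to Dorlas [D]. See [EOS] for the delta potential on an alcove.

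Sections 1 and 2 introduce the operator and its Bloch solutions. Section 3 contains the main calculation. The eigenfunctions are constructed in Section 4 and counted in Section 5.

## 1. Affine roots and the Hamiltonian

Let $R\subset V=\mathbb R^n$ have Weyl group $W$, simple roots $\alpha_1,\dots,\alpha_n$, highest root $\theta$ and Coxeter number $h$. We normalize the inner product by $(\theta,\theta)=2$, so that $\theta^\vee=\theta$. The symbols $Q,Q^\vee,P,P_+,\rho,\rho^\vee$ have their usual meaning. The couplings $k_\alpha>1/2$ are $W$-invariant, and

$$g_\alpha=k_\alpha(k_\alpha-1)(\alpha,\alpha),\qquad \rho_k=\tfrac12\sum_{\alpha\in R_+}k_\alpha\alpha .$$

For $\beta=[\gamma,m]\in Q\times\mathbb Z$ put

$$\beta(x)=(\gamma,x)+mL,\qquad z^\beta=e^{-\beta(x)}.$$

Let $\alpha_0=-\theta$. The simple affine roots $a_j=[\alpha_j,\delta_{j0}]$, $0\le j\le n$, form a basis of $Q\times\mathbb Z$. Their values $a_j(x)$ are linear coordinates on the space of pairs $(x,L)$. Put $z_j=z^{a_j}$. Then $q=e^{-L}$ is a monomial of degree $h$ containing every $z_j$.

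The alcove is $A=\{x\in V: a_j(x)>0\text{ for all }j\}$. We have $H=-\Delta+U$, where

$$U=\sum_{a}\frac{g_a}{4\sinh^2(a(x)/2)}=\sum_a\sum_{l\ge1}g_a\,l\,z^{la}.\tag{1.1}$$

Here $a=[\alpha,m]$, $\alpha\in R$, runs over the positive affine roots, and $g_a=g_\alpha$.

The reflection $s_j$ acts by $s_jx=x-a_j(x)\alpha_j^\vee$ and $s_j\beta=\beta-(\gamma,\alpha_j^\vee)a_j$. It permutes the positive affine roots other than $a_j$. On the spectral variable $\lambda\in V$ we use the action of level $\eta\in\mathbb R$:

$$s_j^\eta\lambda=\lambda-\lambda_j\alpha_j,\qquad \lambda_j=(\lambda,\alpha_j^\vee)+\eta\,\delta_{j0}.\tag{1.2}$$

Thus $s_0^\eta\lambda=s_\theta\lambda+\eta\theta$. For $\eta=0$ we write $s_j\lambda$.

We will also need the function $\tau(x)=\prod_{\alpha\in R_+}\sin(\pi(\alpha,x)/L)^{k_\alpha}$, which is positive on $A$.

**Proposition 1.1.** *For $L>0$ and $0\le\kappa\le1$, the quadratic form of $-\Delta+\kappa U$ is closed and bounded below on the Sobolev space $H^1_0(A)$. It defines a self-adjoint operator with compact resolvent.*

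*If either $\kappa\in[0,1]$ or $L\in(0,\infty)$ varies, there is a sequence of real-analytic functions of that parameter which lists the eigenvalues, with multiplicities, at each of its values.*

*Proof.* We have $|U|\le C\operatorname{dist}(x,\partial A)^{-2}$, so the form is bounded on $H_0^1(A)$ by Hardy's inequality.

The potential $U$ differs by a bounded function from the trigonometric potential

$$U^{\rm tr}=\sum_{\alpha\in R_+}g_\alpha(\pi/L)^2\sin^{-2}(\pi(\alpha,x)/L).$$

The positive function $\tau$ satisfies $(-\Delta+U^{\rm tr})\tau=|2\pi\rho_k/L|^2\tau$. Hence $-\Delta+U$ is bounded below on $C_c^\infty(A)$.

For small $c>0$, the potential $(1+c)U$ corresponds to other couplings greater than $1/2$, so the same holds for it. It follows that $-\Delta+\kappa U\ge-\frac c{1+c}\Delta-C$. This gives the first claim.

After the rescaling $x\mapsto x/L$, the dependence on $L$ is through a scalar factor and a bounded holomorphic perturbation. Both families are thus self-adjoint holomorphic families of type (B) with compact resolvent. The second claim is Rellich's theorem [K, VII, Theorem 3.9 and Remark 4.22]. ∎

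From now on $H$ denotes this operator for $\kappa=1$, or the corresponding differential expression.

For complex $L$ with $\operatorname{Re}L>0$, let $\Sigma\subset V_{\mathbb C}$ be the union of the hyperplanes $(\alpha,x)\in L\mathbb Z+2\pi i\mathbb Z$. We use integrability in the following form.

**Theorem 1.2** ([C2]; see also [EFMV]). *For each homogeneous $W$-invariant polynomial $f$ there is a differential operator $H_f$ with leading term $f(\partial)$ that commutes with $H$. Its coefficients are holomorphic outside $\Sigma$ and periodic under $LQ^\vee+2\pi iQ^\vee$.* ∎

## 2. Bloch series

Consider the non-stationary operator

$$\mathcal H_\eta=H+2i\eta\,q\partial_q,$$

where the derivative is taken at fixed $x$. Write $\lambda^2=(\lambda,\lambda)$. The operator $-\Delta+2i\eta\,q\partial_q-\lambda^2$ multiplies $e^{i(\lambda,x)}z^\beta$ by $-d(\beta)$, where

$$d(\beta)=(\gamma,\gamma)-2i(\lambda,\gamma)-2i\eta m,\qquad\beta=[\gamma,m].\tag{2.1}$$

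For real $\lambda$ and $\eta$ we have $d(\beta)\ne0$ whenever $\gamma\neq0$. We also write $d$ for the operator $z^\beta\mapsto d(\beta)z^\beta$.

The *zero mode* of $u=\sum u_\beta z^\beta$ is $\langle u\rangle=\sum_mu_{[0,m]}q^m$. Let $\mathcal K_j$ be the ring of power series in the $z_l$, $l\ne j$, whose coefficients are Laurent series in $z_j$.

**Proposition 2.1.** *For real $\lambda,\eta$ there are $u\in\mathbb C[[z_0,\dots,z_n]]$ and $\varepsilon=\sum_{m\ge1}\varepsilon_m(\lambda,\eta)q^m$ such that $\psi_{\lambda,\eta}=e^{i(\lambda,x)}u$ satisfies*

$$(\mathcal H_\eta-\lambda^2-\varepsilon)\,\psi_{\lambda,\eta}=0,\qquad\langle u\rangle=1.\tag{2.2}$$

*Their coefficients are rational in $\lambda,\eta$, with no real poles. For any $j$, the pair $(u,\varepsilon)$ is the only solution in $\mathcal K_j\times q\,\mathbb C[[q]]$.*

*Proof.* The equation reads $(d+\varepsilon)u=Uu$. With $u=1+v$, it is equivalent to

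$$\varepsilon=\langle Uu\rangle,\qquad v=T(v):=d^{-1}\big(Uu-\langle Uu\rangle u\big).\tag{2.3}$$

The expression in parentheses has no zero mode, and $U$ has no constant term. So (2.3) can be solved by induction on the degree.

Let $(u',\varepsilon')$ be a second solution. Then

$$(d+\varepsilon'-U)(u'-u)=-(\varepsilon'-\varepsilon)u .$$

Order monomials by their degree in the $z_l$, $l\neq j$, and then by the exponent of $z_j$. Take a lowest monomial $z^\beta$ occurring in $u'-u$ or in $\varepsilon'-\varepsilon$. Then $d(\beta)(u'-u)_\beta=-(\varepsilon'-\varepsilon)_\beta$.

If $\gamma\ne0$, the right side vanishes and $d(\beta)\neq0$. If $\gamma=0$, then $(u'-u)_\beta=0$ by the normalization. In both cases both coefficients vanish, a contradiction. ∎

We define

$$E(\lambda)=\lambda^2+\sum_{m\ge1}\varepsilon_m(\lambda,0)q^m,\qquad \mathcal W(\lambda)=\sum_{m\ge1}\varepsilon_m(\lambda,0)\frac{q^m}m,\tag{2.4}$$

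$$\mathcal B(\lambda)=\frac12\sum_{m\ge1}\frac{\partial\varepsilon_m}{\partial\eta}(\lambda,0)\frac{q^m}m,\qquad\Psi_\lambda=e^{i\mathcal B(\lambda)}\psi_{\lambda,0}.\tag{2.5}$$

Thus $H\Psi_\lambda=E(\lambda)\Psi_\lambda$. The factor $e^{i\mathcal B}$ does not depend on $x$. It is chosen to simplify the formulas of Section 3.

For $0<r<1$ let $\|u\|_r=\sum|u_\beta|r^{\deg z^\beta}$. This is an algebra norm. The number $\|U\|_r$ is finite and tends to $0$ with $r$. For $\lambda\in V_{\mathbb C}$ put

$$\sigma(\lambda)=\min_{\gamma\in P\setminus0}\big|(\gamma,\gamma)-2i(\lambda,\gamma)\big|.$$

We will use the $W$-invariant condition

$$\sigma(\lambda)>6\|U\|_r.\tag{2.6}$$

**Proposition 2.2.** *Assume (2.6) and let $\eta=0$. Then $\|u\|_r\le2$ and $\|\varepsilon\|_r\le6\|U\|_r^2/\sigma(\lambda)$. Both series depend holomorphically on $\lambda$ and the $g_\alpha$. The series $E,\mathcal W,\mathcal B$ converge for $|q|<r^h$.*

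*Proof.* On the ball $\|v\|_r\le1$ we have $\|T(v)\|_r\le6\|U\|_r/\sigma<1$. The Lipschitz constant of $T$ there is at most $5\|U\|_r/\sigma<5/6$. So the fixed point lies in this ball and is holomorphic in the parameters. Since $\langle U\rangle=0$, we have $\varepsilon=\langle Uv\rangle$, which gives the bound on $\varepsilon$.

The derivative $v_1=\partial_\eta v$ at $\eta=0$ satisfies

$$v_1=T'(v)v_1+2i\,d^{-1}q\partial_qv.$$

For every $r'<r$, the last term has finite $r'$-norm and $T'(v)$ is a contraction in that norm. Hence $v_1$ and $\partial_\eta\varepsilon=\langle Uv_1\rangle$ have finite $r'$-norms. ∎

**Proposition 2.3.** *Let $\lambda$ be real and satisfy (2.6). Then the series $\Psi_\lambda$ converges in the domain*

$$\mathcal T=\{(x,L):\ \operatorname{Re}a_j(x)>0\text{ for all }j,\ \ |q|<r^h\}.$$

*For fixed $L$ it continues analytically along every path in $V_{\mathbb C}\setminus\Sigma$. The continuation is jointly holomorphic in $(x,L)$.*

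*Proof.* Fix $L$ with $|q|<r^h$. On the torus $(L\rho^\vee/h+iV)/2\pi iQ^\vee$ we have $|z_j|=|q|^{1/h}<r$ for all $j$. So $u$ converges near this torus and has mean value $1$ on it.

Choose a constant $C_f$ so that the periodic function $w=e^{-i(\lambda,x)}(H_f-C_f)\psi_{\lambda,0}$ has mean zero. Since $H_f$ commutes with $H$, we have $dw=(U-\varepsilon)w$. The frequencies of $w$ lie in $P\setminus0$. Taking mean square norms on the torus gives

$$\sigma(\lambda)\|w\|\le\|dw\|\le2\|U\|_r\|w\|,$$

so $w=0$. Thus $\Psi_\lambda$ is an eigenfunction of all the $H_f$.

Polynomials form a finite module over the $W$-invariant polynomials. By induction on the order, every derivative of $\Psi_\lambda$ is therefore a combination of a fixed finite set of derivatives, with coefficients holomorphic outside $\Sigma$. These derivatives satisfy a linear first order system, which gives the continuation along paths.

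Joint holomorphy follows from Hartogs' lemma [H, §2.2], applied along a chain of polydiscs. The lemma says that a function holomorphic on $\Omega\times D'$, which extends to a larger concentric polydisc $D$ for each point of $\Omega$, is holomorphic on $\Omega\times D$.

The fibers of $\mathcal T$ over $L$ are convex and avoid $\Sigma$. So $u$ is holomorphic on $\mathcal T$, and it is $2\pi i$-periodic in each coordinate $a_j(x)$. Its Laurent expansion in the $z_j$ converges on all of $\mathcal T$, and it coincides with the original series. ∎

## 3. Simple reflections

We begin with rank one. For $k>1/2$ and non-real $\nu$ put

$$c(\nu)=\frac{\Gamma(\nu)}{\Gamma(\nu+k)},\qquad K_\nu(t)=c(\nu)\,e^{\nu t/2}(1-e^{-t})^k\,{}_2F_1(k,k-\nu;1-\nu;e^{-t}).$$

These are Legendre functions up to elementary factors. We need three classical identities (see [DLMF, Chapters 14, 15]):

$$K_\nu''=\Big(\frac{\nu^2}4+\frac{k(k-1)}{4\sinh^2(t/2)}\Big)K_\nu,\tag{3.1}$$

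$$K_\nu+K_{-\nu}=\frac{\Gamma(k)}{\Gamma(2k)}\Big(2\sinh\frac t2\Big)^k{}_2F_1\Big(k+\nu,k-\nu;k+\frac12;-\sinh^2\frac t4\Big),\tag{3.2}$$

$$2\cosh\frac t2\;K_\nu=\frac{\nu+k}{\nu}K_{\nu+1}+\frac{\nu-k}{\nu}K_{\nu-1}.\tag{3.3}$$

The right side of (3.3) is the difference operator of [C1] for $A_1$. It commutes with $\nu\mapsto-\nu$. In other words, (3.3) remains true with the same coefficients when $K_\nu,K_{\nu\pm1}$ are replaced by $K_{-\nu},K_{-(\nu\pm1)}$.

A function of $t$ is called *regular* if it is $t^k$ times an even function holomorphic in $|t|<2\pi$. The function (3.2) is regular.

Now fix $j\in\{0,\dots,n\}$. We use the notation above with $k=k_{\alpha_j}$, and write $c_j$ for $c$. Put

$$t=a_j(x),\qquad\bar x=x-\tfrac t2\alpha_j^\vee,\qquad\bar z^\beta=e^{-\beta(\bar x)}=z^\beta e^{(\gamma,\alpha_j^\vee)t/2}.$$

Here $\bar x$ is the projection of $x$ to the wall $a_j=0$. The variables $t$ and $\bar z_l=\bar z^{a_l}$, $l\ne j$, are independent, and $q$ is a monomial in the $\bar z_l$. In the rest of this section, *degree* means degree in the $\bar z_l$.

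**Theorem 3.1.** *Let $\lambda\in V$ and $\lambda_j=(\lambda,\alpha_j^\vee)\ne0$. Then $E(s_j\lambda)=E(\lambda)$. Put $\zeta_j=1$ for $j>0$, and*

$$\zeta_0(\lambda)=\exp\Big(i\big(\theta,\ L\lambda-\tfrac12\nabla\mathcal W(\lambda)\big)\Big).$$

*Then the combination*

$$\Xi_j(\lambda)=c_j(i\lambda_j)\,\Psi_\lambda+c_j(-i\lambda_j)\,\zeta_j\,\Psi_{s_j\lambda}\tag{3.4}$$

*equals $e^{i(\lambda,\bar x)}$ times a formal power series in the $\bar z_l$ whose coefficients are regular functions of $t$.*

*Proof.* We work at a small real level $\eta$. Thus $\lambda_j$ is given by (1.2) and is still nonzero. For $\beta=[\gamma,m]$ put

$$\nu_\beta=i\lambda_j-(\gamma,\alpha_j^\vee),\qquad G^\pm_\beta=e^{i(\lambda,x)-i\lambda_jt/2}\ \bar z^\beta\,K_{\pm\nu_\beta}(t).$$

Write $U=U_j+U'$, where $U_j$ is the term $a=a_j$ in (1.1).

*The action of $\mathcal H_\eta-U'$.* By (2.1) and (1.2), for any complex $l$,

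$$d(\beta+la_j)=d(\beta)+(\alpha_j,\alpha_j)\,l\,(l-\nu_\beta).$$

Take $l=(\nu_\beta-\xi)/2$. This shows that $-\Delta+2i\eta\,q\partial_q-\lambda^2$ acts on $e^{i(\lambda,x)-i\lambda_jt/2}\bar z^\beta F(t)$ through the operator

$$F\mapsto-(\alpha_j,\alpha_j)\big(F''-\tfrac14\nu_\beta^2F\big)-d(\beta)F$$

when $F=e^{\xi t/2}$, and hence for all $F$. By (3.1),

$$(\mathcal H_\eta-U'-\lambda^2)\,G^\pm_\beta=-d(\beta)\,G^\pm_\beta.\tag{3.5}$$

*The action of $U'$.* The series $U'$ is $s_j$-invariant. So it is a sum of multiples of the expressions

$$z^b+z^{s_jb}=\bar z^b\cdot2\cosh(Mt/2),\qquad b=[\gamma',m'],\quad M=(\gamma',\alpha_j^\vee).$$

All of them have positive degree, and only finitely many have a given degree.

The function $2\cosh(Mt/2)$ is a polynomial in $2\cosh(t/2)$ of the same parity as $M$. By (3.3), multiplication by $z^b+z^{s_jb}$ sends $G_\beta^\pm$ to a finite combination of the $G^\pm_{\beta+b'}$ with $b'\in b+\mathbb Za_j$. *The coefficients of this combination are the same for both signs.* They are rational in $\nu_\beta$, with poles only at integers. We also have $qG^\pm_\beta=G^\pm_{\beta+[0,1]}$.

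*Two solutions with the same coefficients.* We look for

$$\Theta^\pm=G_0^\pm+\sum_{\beta}p_\beta\,G^\pm_\beta,\qquad\tilde\varepsilon\in q\,\mathbb C[[q]],\qquad(\mathcal H_\eta-\lambda^2-\tilde\varepsilon)\,\Theta^\pm=0.\tag{3.6}$$

The sum runs over those $\beta=[\gamma,m]$ of positive degree for which $\gamma\ne0$.

Proceed by induction on the degree, using (3.5). For $\gamma\ne0$, the coefficient of $G^\pm_\beta$ in the equation determines $p_\beta$, because $d(\beta)\neq0$. For $\beta=[0,m]$ it determines $\tilde\varepsilon_m$. In each degree only finitely many $p_\beta$ are nonzero. The numbers $p_\beta$ and $\tilde\varepsilon_m$ do not depend on the sign, and they are analytic in $\eta$ near $0$.

*Comparison with the Bloch series.* Expanding $K_{\pm\nu_\beta}$ in powers of $z_j=e^{-t}$ gives

$$G_\beta^+=e^{i(\lambda,x)}z^\beta\big(c_j(\nu_\beta)+O(z_j)\big),$$

$$G_\beta^-=q^{i\lambda_j\delta_{j0}}\,e^{i(s_j^\eta\lambda,x)}z^{s_j\beta}\big(c_j(-\nu_\beta)+O(z_j)\big).$$

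So $\Theta^+$ and $\Theta^-$ are elements of $\mathcal K_j$ multiplied by $e^{i(\lambda,x)}$ and $q^{i\lambda_j\delta_{j0}}e^{i(s_j^\eta\lambda,x)}$ respectively. Let $N^\pm(q)$ be the zero modes of these elements. Then $N^\pm(0)=c_j(\pm i\lambda_j)\ne0$, and the coefficients of $N^\pm$ are analytic in $\eta$.

Divide $\Theta^\pm$ by $N^\pm$. In the equation (3.6), this replaces $\tilde\varepsilon$ by $\tilde\varepsilon-2i\eta\,q\partial_q\log N^\pm$. The factor $q^{i\lambda_j\delta_{j0}}$ is accounted for by the identity $(s^\eta_j\lambda)^2=\lambda^2+2\eta\lambda_j\delta_{j0}$. The uniqueness in Proposition 2.1 now gives

$$\Theta^+=N^+\psi_{\lambda,\eta},\qquad\Theta^-=N^-q^{i\lambda_j\delta_{j0}}\,\psi_{s_j^\eta\lambda,\eta},\tag{3.7}$$

$$\varepsilon(\lambda,\eta)-\varepsilon(s_j^\eta\lambda,\eta)=2i\eta\,q\partial_q\log(N^-/N^+).\tag{3.8}$$

*The limit $\eta\to0$.* Setting $\eta=0$ in (3.8) gives $E(s_j\lambda)=E(\lambda)$. By continuity, $E$ and $\mathcal W$ are $W$-invariant on all of $V$.

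Next differentiate (3.8) at $\eta=0$, and integrate with respect to $dq/q$. We have $\partial_\eta(s_j^\eta\lambda)=\delta_{j0}\theta$ and $(\theta,\nabla\mathcal W(s_\theta\lambda))=-(\theta,\nabla\mathcal W(\lambda))$. Therefore, at $\eta=0$,

$$\frac{N^-}{N^+}=\frac{c_j(-i\lambda_j)}{c_j(i\lambda_j)}\exp\Big(i\mathcal B(s_j\lambda)-i\mathcal B(\lambda)-\tfrac i2\delta_{j0}\big(\theta,\nabla\mathcal W(\lambda)\big)\Big).$$

At $\eta=0$ we also have $q^{i\lambda_0}=e^{iL(\lambda,\theta)}$. Hence (3.7) yields

$$\Xi_j(\lambda)=\frac{c_j(i\lambda_j)\,e^{i\mathcal B(\lambda)}}{N^+(q)}\,(\Theta^++\Theta^-).$$

The prefactor is a power series in $q$, and so in the $\bar z_l$. Finally,

$$G_\beta^++G^-_\beta=e^{i(\lambda,\bar x)}\,\bar z^\beta\,(K_{\nu_\beta}+K_{-\nu_\beta}),$$

and the last factor is regular by (3.2). ∎

The series $E$ and $\mathcal W$ have real coefficients for $\lambda\in V$. Indeed, complex conjugation in (2.3) at $\eta=0$ replaces $\lambda$ by $-\lambda$. Let $w_0$ be the longest element of $W$. The map $x\mapsto-w_0x$ permutes the $a_j$ and preserves $U$, so $E(-w_0\lambda)=E(\lambda)$. By $W$-invariance, $E(-\lambda)=E(\lambda)$.

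## 4. Bethe functions

In this section $\lambda\in V$ is regular, that is, $(\lambda,\alpha)\ne0$ for all roots. We assume (2.6) for some $r$ with $e^{-L/h}<r<1$.

**Proposition 4.1.** *The function $t^{-k_{\alpha_j}}\Xi_j(\lambda)$ extends holomorphically to a neighborhood of the open face $a_j=0$ of $A$. The extension is $s_j$-invariant.*

*Proof.* Allow $L$ to be complex. Consider a torus on which the $|\bar z_l|$ are fixed and less than $1$, with $|q|<r^h$. If $t\ne0$ is small, the corresponding points $x$ avoid $\Sigma$. If also $\operatorname{Re}t>0$, they lie in $\mathcal T$.

By Proposition 2.3, the function $t^{-k_{\alpha_j}}e^{-i(\lambda,\bar x)}\Xi_j(\lambda)$ is holomorphic for $\bar z$ near this torus and $t$ in the universal cover of a small punctured disc. Expand it in a Laurent series in $\bar z$. The coefficients are holomorphic in $t$ on the cover.

For $\operatorname{Re}t>0$ these coefficients are those of the formal series in Theorem 3.1, divided by $t^{k_{\alpha_j}}$. So they are even functions, holomorphic at $t=0$. The Laurent series converges uniformly on a small circle $|t|=\mathrm{const}$. By the maximum principle it converges in the disc, to an even holomorphic function of $t$.

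It remains to note that $s_j$ fixes $\bar x$ and changes the sign of $t$. ∎

Let $c_\alpha$ be the function $c$ for $k=k_\alpha$. Define the odd continuous functions

$$\varphi_\alpha(y)=\arg\Gamma(k_\alpha+iy)-\arg\Gamma(1+iy),\qquad y\in\mathbb R.$$

They satisfy $c_\alpha(-iy)/c_\alpha(iy)=-e^{2i\varphi_\alpha(y)}$. By Stirling's formula $\varphi_\alpha'$ is bounded, and $\varphi_\alpha(y)\to\frac\pi2(k_\alpha-1)$ as $y\to+\infty$.

The *Yang–Yang function* is

$$\mathcal Y(\lambda)=\frac L2\lambda^2-\sum_{\alpha\in R_+}(\alpha,\alpha)\int_0^{(\lambda,\alpha^\vee)}\varphi_\alpha(y)\,dy-\frac12\mathcal W(\lambda).\tag{4.1}$$

It is real and $W$-invariant, and $2\,\partial\mathcal Y/\partial L=E$ by (2.4). The *Bethe equations* are

$$\nabla\mathcal Y(\lambda)=L\lambda-2\sum_{\alpha\in R_+}\varphi_\alpha\big((\lambda,\alpha^\vee)\big)\,\alpha-\frac12\nabla\mathcal W(\lambda)=2\pi\mu,\qquad\mu\in P.\tag{4.2}$$

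The *Bethe function* is

$$\Phi_\lambda=\sum_{w\in W}\mathbf c(w\lambda)\,\Psi_{w\lambda},\qquad\mathbf c(\lambda)=\prod_{\alpha\in R_+}c_\alpha\big(i(\lambda,\alpha^\vee)\big).\tag{4.3}$$

**Theorem 4.2.** *If $\lambda$ satisfies (4.2), then $\Phi_\lambda/\tau$ is real-analytic on the closed alcove, and $\Phi_\lambda$ is an eigenfunction of the self-adjoint operator $H$ with eigenvalue $E(\lambda)$. The functions $\Phi_\lambda$ belonging to distinct $W$-orbits are nonzero and linearly independent.*

*Proof.* All terms of (4.3) satisfy the differential equation with the same eigenvalue, by Theorem 3.1.

*Faces.* Fix $j$, and group the terms in pairs $\lambda',s_j\lambda'$, where $\lambda'\in W\lambda$. Such a pair is a multiple of $\Xi_j(\lambda')$ provided that

$$\frac{\mathbf c(s_j\lambda')}{\mathbf c(\lambda')}=\frac{c_j(-i\lambda'_j)}{c_j(i\lambda'_j)}\,\zeta_j(\lambda').\tag{4.4}$$

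For $j>0$ this holds identically.

Let $j=0$, and put $S_\alpha=-\exp\big(2i\varphi_\alpha((\lambda',\alpha^\vee))\big)$. The reflection $s_\theta$ fixes the roots orthogonal to $\theta$, and $-s_\theta$ permutes the remaining positive roots. So the left side of (4.4) is $\prod_{(\alpha,\theta)>0}S_\alpha$. The right side is $S_\theta^{-1}\zeta_0(\lambda')$.

For positive $\alpha\ne\theta$ we have $(\alpha,\theta)\in\{0,1\}$. Hence (4.4) becomes

$$\zeta_0(\lambda')=\prod_{\alpha\in R_+}S_\alpha^{(\alpha,\theta)}.$$

The signs cancel, since $\sum_{\alpha\in R_+}(\alpha,\theta)=2(\rho,\theta^\vee)$ is even. What remains is the condition $(\theta,\nabla\mathcal Y(\lambda'))\in2\pi\mathbb Z$. It holds because $\nabla\mathcal Y(w\lambda)=2\pi w\mu$.

Near the open face $a_j=0$, the function $\tau$ is $t^{k_{\alpha_j}}$ times a nonvanishing $s_j$-invariant analytic function. By Proposition 4.1, $F=\Phi_\lambda/\tau$ is therefore holomorphic and $s_j$-invariant near that face.

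*Corners.* Let $x_0\in\partial A$. Its stabilizer $W_0$ is the finite group generated by the $s_j$ with $a_j(x_0)=0$. Take a small complex ball $B$ centered at $x_0$, and put $B'=B\setminus\Sigma$.

By Proposition 2.3, $F$ continues along every path in $B'$. The fundamental group of $B'/W_0$ is generated by the half-turns around the faces of $A$ through $x_0$ [Br]. Each of them fixes $F$. So $F$ is single-valued and $W_0$-invariant on $B'$.

The function $F$ is holomorphic near some point of each reflecting hyperplane. Its negative Laurent coefficients in the normal direction thus vanish on an open subset of that hyperplane, and hence identically. So $F$ is holomorphic outside a set of complex codimension two, and therefore on all of $B$.

*The domain of $H$.* Put $k_*=\min k_\alpha>1/2$. Then $\Phi_\lambda=\tau F$ is continuous on $\bar A$, vanishes on $\partial A$, and satisfies

$$|\nabla\Phi_\lambda|\le C\operatorname{dist}(x,\partial A)^{k_*-1}.$$

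Thus $\Phi_\lambda\in H_0^1(A)$. Since it solves the differential equation, it is an eigenfunction of the self-adjoint operator.

*Independence.* On the tube $A+iV$, translation by $2\pi ib$, $b\in Q^\vee$, multiplies the nonzero function $\Psi_\lambda$ by $e^{-2\pi(\lambda,b)}$. These characters are distinct for distinct real $\lambda$. Moreover $\mathbf c(w\lambda)\ne0$ for all $w$. ∎

## 5. The spectrum

For $M>0$ let $P(M)$ be the set of $\mu\in\rho+P_+$ such that $|(\mu,\gamma)|>M$ for all $\gamma\in P$ with $0<|\gamma|<M$. Its complement in $\rho+P_+$ lies in finitely many slabs, so $P(M)$ has density one.

**Main Theorem.** *Let $R$ be a reduced irreducible root system and let $k_\alpha>1/2$. There is $L_0=L_0(R,k)$ with the following properties.*

*a) Let $L>L_0$. Then $\mathcal W$ converges for all $\lambda\in V$, and $\mathcal Y$ is strictly convex. For each $\mu\in\rho+P_+$ the Bethe equations (4.2) have exactly one solution $\lambda_\mu\in V$, and it is strictly dominant. The spectrum of $H$, counted with multiplicities, is*

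$$E_\mu=E(\lambda_\mu)=2\,\frac{\partial\mathcal Y}{\partial L}(\lambda_\mu),\qquad\mu\in\rho+P_+.$$

*Every eigenspace has a basis consisting of the corresponding functions $\Phi_{\lambda_\mu}$.*

*b) Each $E_\mu$ extends to a real-analytic function of $L\in(0,\infty)$. For every $L>0$ these functions give the whole spectrum of $H$, with multiplicities.*

*c) For every $L>0$ there is $M$ such that the following holds for all $\mu\in P(M)$. The series $\mathcal W$ converges in the unit ball centered at $\frac{2\pi}L(\mu+\rho_k-\rho)$, and (4.2) has a solution $\lambda$ in this ball. The corresponding functions $\Phi_\lambda$ are linearly independent eigenfunctions with eigenvalues $E(\lambda)$. They account for a part of the spectrum of density one.*

*Proof.* a) We treat all the operators $-\Delta+\kappa U$, $0\le\kappa\le1$, at once. They correspond to couplings $k_\alpha(\kappa)>1/2$ that are analytic in $\kappa$, with $k_\alpha(0)=1$.

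Let $\sigma_0=\min_{\gamma\in P\setminus0}(\gamma,\gamma)$. In the tube $|\operatorname{Im}\lambda|\le\sqrt{\sigma_0}/4$ we have $\sigma(\lambda)\ge\sigma_0/2$. Fix $r$ with $12\|U\|_r<\sigma_0$. Then (2.6) holds throughout the tube, for all $\kappa$.

By Proposition 2.2, $\mathcal W$ is bounded in the tube, uniformly for $|q|<r^h$ and $\kappa\in[0,1]$. By Cauchy's estimates, so are its first and second derivatives on $V$. The functions $\varphi_\alpha'$ are uniformly bounded too. Hence the Hessian of $\mathcal Y$ differs from $L\cdot\mathrm{id}$ by an operator of norm at most $C$, where $C$ is independent of $\lambda$, $\kappa$ and $L$.

Choose $L_0>\max(C,-h\log r)$, and let $L>L_0$. Then $\mathcal Y$ is strictly convex, and

$$\lambda\mapsto\lambda-L^{-1}\big(\nabla\mathcal Y(\lambda)-2\pi\mu\big)\tag{5.1}$$

is a contraction of $V$. So $\lambda_\mu$ exists and is unique. It is analytic in $\kappa$ and $L$ by the implicit function theorem.

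The map $\nabla\mathcal Y$ is $W$-equivariant, so $s_\alpha\lambda_\mu\neq\lambda_\mu$ for every root. Strict convexity, applied to these two points, gives $(\lambda_\mu,\alpha)(\mu,\alpha)>0$. Thus $\lambda_\mu$ is strictly dominant. By Theorem 4.2, the $\Phi_{\lambda_\mu}$ are linearly independent eigenfunctions for each $\kappa$.

It remains to count them. Let $\mathsf E_l(\kappa)$ be the analytic eigenvalue branches of Proposition 1.1. At every $\kappa$, the number $E_\mu(\kappa)$ equals one of the countably many numbers $\mathsf E_l(\kappa)$. So the analytic function $E_\mu$ coincides identically with some branch.

Choose a value of $\kappa$ at which distinct functions among the $\mathsf E_l$ take distinct values; only countably many values are excluded. Linear independence at this $\kappa$ shows that no function occurs more often among the $E_\mu$ than among the $\mathsf E_l$. Hence there is an injection $\mu\mapsto l(\mu)$ with $E_\mu\equiv\mathsf E_{l(\mu)}$.

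At $\kappa=0$ we have $\varphi_\alpha=0$, $\mathcal W=0$ and $E_\mu=|2\pi\mu/L|^2$. This is the full Dirichlet spectrum of the alcove, with eigenfunctions $\sum_w\operatorname{sgn}(w)e^{2\pi i(w\mu,x)/L}$. The multiplicities are finite, so the injection is a bijection. Taking $\kappa=1$ proves a).

b) Repeat the counting argument with $L$ as the parameter. On $(L_0,\infty)$ it identifies the functions $E_\mu$, bijectively by a), with the branches of Proposition 1.1. These branches are analytic on $(0,\infty)$ and give the whole spectrum there.

c) Fix $L$ and $r\in(e^{-L/h},1)$. Let $\lambda^0=\frac{2\pi}L(\mu+\rho_k-\rho)$.

As $M\to\infty$, we have $\sigma(\lambda)\to\infty$ uniformly for $\mu\in P(M)$ and complex $\lambda$ with $|\lambda-\lambda^0|\le2$. Indeed, the real part of $(\gamma,\gamma)-2i(\lambda,\gamma)$ is at least $|\gamma|^2-4|\gamma|$. For each of the finitely many $\gamma$ in any given ball, its imaginary part tends to infinity in absolute value.

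So (2.6) holds for large $M$. By Proposition 2.2 and Cauchy's estimate, $\nabla\mathcal W\to0$ uniformly on the real unit ball about $\lambda^0$. On the same ball $(\lambda,\alpha^\vee)\to+\infty$ for all $\alpha\in R_+$, and therefore

$$2\sum_{\alpha\in R_+}\varphi_\alpha\big((\lambda,\alpha^\vee)\big)\alpha\ \longrightarrow\ 2\pi(\rho_k-\rho).$$

For large $M$ the map (5.1) thus sends this ball into itself, and it has a fixed point by Brouwer's theorem. The fixed point is strictly dominant, and different $\mu$ give different fixed points. Theorem 4.2 applies to them.

The resulting eigenvalues are $|2\pi\mu/L|^2+O(|\mu|)$. On the other hand, $H$ is a bounded perturbation of $-\Delta+U^{\rm tr}$. The latter has a complete set of eigenfunctions, given by $\tau$ times the Jacobi polynomials of $R$, with eigenvalues $|2\pi(\mu+\rho_k-\rho)/L|^2$, $\mu\in\rho+P_+$. By the min–max principle, the counting function of our eigenvalues is asymptotic to that of the whole spectrum. ∎

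**Corollary 5.1.** *For $L>L_0$, let $\lambda_\mu^{\rm as}$ be the solution of the asymptotic Bethe equations, that is, of (4.2) with $\mathcal W$ omitted. Then $|\lambda_\mu-\lambda_\mu^{\rm as}|\le Ce^{-L}/L$, where $C$ is independent of $\mu$ and $L$.*

*Proof.* The function $\nabla\mathcal W$ is bounded for $\lambda\in V$, $|q|<r^h$, and vanishes at $q=0$. So it is $O(e^{-L})$ uniformly on $V$. The Hessian of $\mathcal Y$ is bounded below by a positive constant times $L$. ∎

*Type A.* For $N$ particles with $\sum_l\lambda_l=0$, in the standard coordinates and with $\varphi=\varphi_\alpha$, the equations (4.2) read

$$L\lambda_l-2\sum_{m\ne l}\varphi(\lambda_l-\lambda_m)-\tfrac12(\nabla\mathcal W)_l=2\pi\mu_l,\qquad e^{2i\varphi(y)}=\frac{\Gamma(k+iy)\,\Gamma(1-iy)}{\Gamma(k-iy)\,\Gamma(1+iy)}.$$

These are the equations of [NS], written in the center of mass frame.

*Rank one.* Put $y=(\lambda,\alpha)$. The first step of (2.3) gives $\varepsilon_1=4k^2(k-1)^2/(1+y^2)$. So (4.2) becomes

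$$Ly-4\varphi(y)+\frac{8k^2(k-1)^2\,y}{(1+y^2)^2}\,q+O(q^2)=2\pi m,\qquad m=1,2,\dots$$

For $k=2$ we have $\varphi(y)=\arctan y$, and the formula can be checked independently. Hermite's solution of the Lamé equation gives the condition $Ly-4\omega\in2\pi\mathbb Z$, where $y=\tan\omega+4q\sin2\omega+O(q^2)$. Eliminating $\omega$ gives the same correction $32yq/(1+y^2)^2$.

For $L\le L_0$ we do not claim that $\mathcal W$ converges at the levels excluded in part c). Those levels are reached only through part b). It is natural to expect that the norm of $\Phi_\lambda$ is given by the Hessian determinant of $\mathcal Y$, as in Gaudin's formula, and that the method extends to the twisted and relativistic operators. These questions are not treated here.
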